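\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{result}{Result}

\newcommand{\tO}{\tilde O}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Random Walks in Directed Graphs\\ in Polylogarithmic Depth and Almost-Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far the simulation of a random walk can be parallelized. In a weighted directed graph with $n$ vertices and $m$ edges, an $L$-step walk can be generated one step at a time with $O(m+L)$ work. It can also be generated in polylogarithmic depth by doubling, but that takes about $m+nL$ work, which is quadratic for a walk of length $n$ in a sparse graph.

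We give an algorithm with polylogarithmic depth and $(m+L)^{1+o(1)}$ work. It makes no assumption on the mixing time, the stationary distribution, or the edge weights. The work is $\tO(m+L)$ whenever $m\ge nL^{\Omega(1)}$. The main tool is a structural lemma: every absorbing Markov chain can be accelerated, by stopping rules of nearly linear total size, so that an average state is revisited only polylogarithmically often.

We also compute single-pair, single-source, single-target, and single-node Personalized PageRank with $\tO(m)$ work and polylogarithmic depth for every termination probability $\alpha$. Both bounds are polylogarithmic in $1/\alpha$.
\end{abstract}

\section{Introduction}

Let $P$ be the transition matrix of a weighted directed graph with $n$ vertices and $m\ge n$ edges. Two random-walk probabilities are widely used. One is the $L$-step probability $P^L(s,t)$. The other is the Personalized PageRank (PPR) score
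\[
\pi(s,t)=\alpha\sum_{j\ge0}(1-\alpha)^jP^j(s,t),
\]
in which the walk terminates with probability $\alpha$ before each step.

Bertram, Jensen, Thorup, Wang, and Yan~\cite{BJTWY25} determined, up to logarithmic factors, the complexity of estimating $\pi(s,t)$ above a threshold $\delta$ in a range of query models. For a worst-case pair it is $\tilde\Theta(\min\{m,1/\delta\})$. The two terms come from power iteration and from Monte Carlo simulation. Their work assumes that $\alpha$ is a constant, so all relevant walks are short.

Long walks raise a difficulty that this assumption hides. Power iteration and Monte Carlo simulation both advance one step at a time, so they take about $1/\alpha$, or $L$, consecutive rounds on any number of processors. This is a serious cost on the massive graphs that motivate the subject. A line of work has therefore tried to generate long walks in few rounds~\cite{Teng95,DGP11,BCX11,LMOS20,KLNT21}.

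These methods prepare pieces of walks before knowing which pieces will be used, and they pay for the unused ones. For a single walk, the best work bound that we know in polylogarithmic depth is the folklore $\tO(m+nL)$. Sequential simulation costs only $O(m+L)$. We show that this gap is subpolynomial.

\subsection{Our results}

The \emph{work} of a parallel algorithm is its total number of operations. Its \emph{depth} is the length of its longest chain of dependent operations.

\paragraph{Simulating long walks.} The formal version of our main result is Theorem~\ref{thm:main}.

\begin{result}[Informal]\label{res:walk}
In any weighted directed graph, $q$ independent $L$-step walks from prescribed vertices can be generated in polylogarithmic depth with $m\cdot 2^{O(\sqrt{\log L\,\log\log(mqL)})}+qL$ work, up to polylogarithmic factors. If $m+qL\ge nL^{\Omega(1)}$, the work is $\tO(m+qL)$.
\end{result}

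The input and output together have size $\Theta(m+qL)$. For one walk with $L=n$ and $m=O(n)$, the work drops from $\tO(n^2)$ to $n^{1+o(1)}$. As far as we know, the result is new even for undirected graphs.

\paragraph{Estimating probabilities.} The following is stated formally in Theorems~\ref{thm:ppr} and~\ref{thm:lstep}.

\begin{result}[Informal]\label{res:ppr}
For every $\alpha$, all four PPR problems of~\cite{BJTWY25} can be solved with $\tO(m)$ work and polylogarithmic depth, where the logarithms include $\log(1/\alpha)$ and $\log(1/\delta)$. All probabilities $P^L(s,\cdot)$ above $\delta$ can be estimated in polylogarithmic depth with $(m+L/\delta)^{1+o(1)}$ work.
\end{result}

By the lower bound of~\cite{BJTWY25}, the work for single-pair PPR is optimal up to polylogarithmic factors when $\delta\le1/m$. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering
\begin{tabular}{llll}
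\toprule
Problem & Method & Work & Depth\\
\midrule
One $L$-step walk & step by step & $m+L$ & $L$\\
 & doubling (folklore) & $m+nL$ & $1$\\
 & \textbf{Theorem~\ref{thm:main}} & $(m+L)^{1+o(1)}$ & $1$\\
\midrule
A row or column of PPR & power iteration & $m/\alpha$ & $1/\alpha$\\
 & repeated squaring & $n^\omega$ & $1$\\
 & directed solvers~\cite{CKK18,PS22} & $m$ & stated sequentially\\
 & \textbf{Theorem~\ref{thm:ppr}} & $m$ & $1$\\
\bottomrule
\end{tabular}
\caption{Polylogarithmic factors are omitted. Here $\omega$ is the matrix multiplication exponent.}
\label{tab}
\end{table}

The results have three limitations. For a single walk in a sparse graph, the work is almost linear rather than nearly linear. The exponents of the logarithms are large. Finally, as in the analysis of~\cite{CKK18}, we count arithmetic operations and do not analyze bit complexity.

\subsection{Other related work}\label{sec:related}

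The closest work is that of {\L}\k{a}cki, Mitrovi\'c, Onak, and Sankowski~\cite{LMOS20} and of Kapralov, Lattanzi, Nouri, and Tardos~\cite{KLNT21}. They stitch short walks into long ones in the massively parallel model, and budget the short walks by expected demand. They use very few rounds, but their total memory exceeds the graph size by a factor polynomial in $L$. Stitching goes back at least to~\cite{DGP11,BCX11}. Teng~\cite{Teng95} and Anari, Hu, Saberi, and Schild~\cite{AHSS21} sample walks in polylogarithmic depth using dense matrix powers. Recent work on PPR gives instance-optimal single-pair algorithms~\cite{BJTWY26} and, for undirected graphs, local algorithms suited to small $\alpha$~\cite{WY26,LXYZ26}.

Several of our ingredients have earlier sources. Skipping part of a walk by solving for an exit distribution is the shortcutting idea of Kelner and M\k{a}dry~\cite{KM09}, developed further by Schild~\cite{Sch18}, for sampling spanning trees sequentially. The description of a stopping rule by its exit frequencies is due to Lov\'asz and Winkler~\cite{LW95}. The trace of the Green's function is the running time of Wilson's algorithm~\cite{Wil96}. Records under a random order appear in Cohen's least-element lists~\cite{Coh97}, and random elimination orders appear in~\cite{KS16}. Our main new ingredients are Lemma~\ref{lem:shortcut} and the way it is iterated.

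The linear solver behind Result~\ref{res:ppr} is a parallel assembly of known ideas. These are block elimination~\cite{KLP16,CKK18,PS22}, sparsification on expanders~\cite{CKP17}, singular-value approximation~\cite{APP23}, and diagonal scaling~\cite{CKP16,AJSS19}. Polylogarithmic depth is known for symmetric systems~\cite{PS14,LST26}. We know of no such published statement for directed systems with nearly linear work, so we include a proof.

\section{Preliminaries}

\subsection{Notations}

We use a randomized concurrent-read PRAM with unit-cost real arithmetic, including roots and rounding of polynomially bounded numbers. Sorting, prefix sums, and sparse matrix--vector products take nearly linear work and polylogarithmic depth.

Each theorem fixes a parameter $H\ge4$ that bounds the quantities in its statement, and we write $\ell=\log_2H$. The word ``polylogarithmic'' and the notation $\tO$ refer to $\ell^{O(1)}$. All matrices have dimension $H^{O(1)}$, and $\nnz$ denotes the dimension plus the number of nonzero entries.

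\emph{With high probability} (whp) means with probability $1-H^{-c}$, for any desired constant $c$. An algorithm \emph{generates} a random object whp if its output can be coupled to equal an exact sample whp. By Markov's inequality, if an event involving two independent random objects holds whp, then whp over the first it holds whp over the second. We call this \emph{averaging}.

\subsection{Paper Organization}

Section~\ref{sec:walks} proves Result~\ref{res:walk}, using Lemma~\ref{lem:solve} below. Section~\ref{sec:prob} proves that lemma and Result~\ref{res:ppr}. The proof of one sparsification lemma is in Appendix~\ref{app}.

\subsection{Chains and Green's functions}

A \emph{chain} is a nonnegative square matrix $Q$ with row sums at most $1$ and spectral radius less than $1$. Its walk moves from $x$ to $y$ with probability $Q(x,y)$ and \emph{dies} with the remaining probability.

The Green's function is $G_Q=(I-Q)^{-1}$. The entry $G_Q(y,x)$ is the expected number of visits to $x$ by the walk from $y$. Thus
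\[
G_Q(y,x)=\Pr\nolimits_y[\text{hit }x]\cdot G_Q(x,x),\qquad\text{and so}\qquad \|G_Q\|_\infty\le\tr G_Q .
\]
Decreasing entries of $Q$, or passing to a principal submatrix, does not increase any entry of $G_Q$. We call $Q$ \emph{tame} if $\tr G_Q\le H^{O(1)}$.

\begin{lemma}\label{lem:solve}
Let $Q$ be a tame chain and $c$ a constant. With $\tO(\nnz Q)$ work and polylogarithmic depth, whp we can compute
\begin{enumerate}
\item[(a)] $G_Qb$ and $G_Q^\top b$, for a given $b$, with entrywise error at most $H^{-c}\|b\|_\infty$;
\item[(b)] numbers $d(x)$ with $G_Q(x,x)\le d(x)\le4G_Q(x,x)$ for all $x$.
\end{enumerate}
\end{lemma}

\section{Simulating Random Walks}\label{sec:walks}

\subsection{Known upper bounds}

The doubling method draws a successor for every pair of a vertex and a time, and composes the resulting $L$ maps along a binary tree. This takes $\tO(m+nL)$ work.

It is natural to try to save work by preparing pieces of length about $2^j$ from only a $2^{-j}$ fraction of the vertices. The obstacle is a \emph{trap}: a set of vertices that the walk is unlikely to enter, but in which it stays for a long time once there. A walk may pass through many traps, each determined by how it left the previous one. Preparing enough pieces for all possible traps is too expensive, while preparing them on demand is sequential.

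\subsection{Our upper bounds}

\begin{theorem}\label{thm:main}
Let $P$ be an $n\times n$ stochastic matrix with $m$ nonzero entries, let $s_1,\dots,s_q$ be states, and let $H\ge mqL/p_f$. For every integer $D$ with $1\le D\le\ell$, there is an algorithm with polylogarithmic depth and
\[
\tO\bigl(m\,\ell^{O(D)}+nL^{1/D}+qL\bigr)
\]
work whose output is within total variation distance $p_f$ of $q$ independent $L$-step walks from $s_1,\dots,s_q$. The hidden constants do not depend on $D$.
\end{theorem}

The two bounds in Result~\ref{res:walk} follow by taking $D=\max\{1,\lceil\sqrt{\log L/\log\ell}\,\rceil\}$, or by taking $D$ to be a large constant.

\subsubsection{Technical Overview}

We measure the cost of traps by $\tr G_Q$. Stitching from random landmarks simulates any chain with an additive overhead of $\tO(\tr G_Q)$ (Lemma~\ref{lem:stitch}). For walks of length $L$, however, this trace may be as large as $nL$.

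To reduce it, we order the states at random and give each state $v$ a region. The region contains the states from which the walk has a noticeable chance of reaching $v$ before any earlier state in the order. From $v$, the accelerated chain jumps directly to the exit of this region. The regions have polylogarithmic overlap, and the accelerated chain has nearly linear trace, whatever the original trace was (Lemma~\ref{lem:shortcut}).

Two tasks remain: finding the regions, and recovering the steps hidden inside a jump. Each requires simulating a chain whose trace is comparable to that of the \emph{original} chain. We avoid this circularity by increasing the time horizon in $D$ stages. Each stage multiplies the horizon, and hence the trace, by $L^{1/D}$, and acceleration then resets the trace. We sample the walk in the last chain and undo the stages in reverse order.

\subsubsection{Chains with small trace}

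Given an order on the states, a \emph{record} of a walk is a state that, when first visited, precedes in the order all states visited before it.

\begin{lemma}\label{lem:stitch}
Let $Q$ be a tame chain. The following can be done whp in polylogarithmic depth.
\begin{enumerate}
\item[(a)] Generate independent walks from $q\le H^{O(1)}$ given states, each run until it dies. The work is $\tO(\nnz Q+\tr G_Q+\mu)$, where $\mu$ is the expected total number of visits made by these walks.
\item[(b)] Given a uniformly random order, generate the record list of a walk $W_x$ from every state $x$, with $\tO(\nnz Q+\tr G_Q)$ work. The walks $W_x$ may depend on each other, but the family $(W_x)_x$ is independent of the order.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Copies.} Compute $d(x)$ by Lemma~\ref{lem:solve}(b). Replace $x$ by $\lceil d(x)\rceil$ copies, and let the walk choose a uniform copy whenever it enters $x$. The number $N'$ of copies satisfies $\tr G_Q\le N'\le5\tr G_Q$.

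A walk started at a copy of $x$ visits that copy at most $1+G_Q(x,x)/d(x)\le2$ times in expectation. It therefore returns with probability at most $1/2$. Hence, whp, a walk visits every copy $O(\ell)$ times. For part (a), we also add $q$ \emph{sources}, which have no incoming transitions and move to the given states.

\step{Landmarks.} Let $S_0$ be the set of copies, and let $S_{j+1}$ keep each element of $S_j$ independently with probability $1/2$. Choose $J=\Theta(\ell)$ so that $S_J=\emptyset$ whp. A \emph{$j$-segment} starts at a source or an element of $S_j$ and runs until its next visit to $S_j$, or until it dies. We count death as a step. Let $\len_j(x)$ be the expected number of steps of a $j$-segment from $x$.

The landmarks are independent of the walk, and each copy is visited $O(\ell)$ times. So whp a walk makes $O(\ell^2)$ visits to $S_j$ before its next visit to $S_{j+1}$, and $O(2^j\ell^2)$ steps before its next visit to $S_j$. By averaging, we may fix the landmarks so that these bounds hold whp for every start and every $j$. We may also assume $|S_j|=O(N'2^{-j}+\ell)$.

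From any copy, the expected remaining length is at most $N'$. Thus $\len_j(x)=O(\min\{2^j\ell^2,N'\})$, and
\begin{equation}\label{eq:len}
\sum_{x\in S_j}\len_j(x)=\tO(N').
\end{equation}

\step{Budgets.} We will produce $k_j(x)$ independent $j$-segments from $x$. Sources have $k_j=1$ for all $j$. The other budgets are defined for $j=J-1,\dots,0$.

Let $u_j(x)$ be the expected number of $j$-segments from $x$ contained in all the prescribed $(j+1)$-segments. For sources and for $x\in S_{j+1}$, this number is exactly $k_{j+1}(x)$. For $x\in S_j\setminus S_{j+1}$, it is an expected number of visits by walks killed on $S_{j+1}$. All these values come from one application of Lemma~\ref{lem:solve}(a), to the matrix obtained by multiplying each row of $Q$ by the fraction of its state's copies that lie outside $S_{j+1}$.

Put $\eps=1/J$. For $x\in S_j$, choose an integer
\[
k_j(x)=u_j(x)/(1-\eps)+\Theta(J\ell),
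\]
with a large constant in the last term. Set aside $\Theta(\ell)$ of these segments as \emph{spares}.

We check that the rest suffice. The number of visits that one killed walk makes to $x$ is zero or, with some probability $h$, geometric with some mean $g\le2$. For $t=\eps/2$, its moment generating function at $t$ is at most
\[
1+\frac{htg}{1-tg}\le\exp\Bigl(\frac{t\,hg}{1-\eps}\Bigr).
\]
The means $hg$ sum to $u_j(x)$. By independence, the demand at $x$ exceeds $u_j(x)/(1-\eps)+2r/\eps$ with probability at most $e^{-r}$. Take $r=\Theta(\ell)$.

Let $\Xi_j=\sum_xk_j(x)\len_j(x)$, with sources included. By Wald's identity, $\sum_xu_j(x)\len_j(x)=\Xi_{j+1}$. Hence~\eqref{eq:len} gives $\Xi_j\le\Xi_{j+1}/(1-\eps)+\tO(N')$. Since $\Xi_J=O(\mu)$, every level has $\sum_xk_j(x)\le\Xi_j=\tO(\mu+N')$.

\step{Assembly.} The $0$-segments are single transitions, which we draw by binary search in prefix sums of the rows. We build the $(j+1)$-segments in $O(\ell^2)$ synchronous rounds. In each round, every unfinished segment takes the next unused $j$-segment from its current endpoint. Requests to the same endpoint are served in index order, by sorting.

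Every piece is used at most once and is assigned without looking at it. With unlimited supplies, the new segments would therefore be independent and exactly distributed. Whp no supply runs out, and induction on $j$ gives the required coupling. The $J$-segments from the sources are the walks in (a). We write them out by expanding their concatenation trees with prefix sums.

For (b), start $W_x$ at a uniform copy of $x$. Whenever it stands at $y\in S_j\setminus S_{j+1}$, append the first spare $j$-segment from $y$ that $W_x$ itself has not used. Whp it dies after $O(J\ell^2)$ segments without exhausting any spares. Nothing in this construction looks at the order.

With each segment we store its record list. The list of a concatenation is obtained by filtering the lists of its pieces. For a fixed walk and a random order, the number of records is a sum of independent indicators with means $1,1/2,1/3,\dots$. All lists therefore have length $O(\ell)$ whp.
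\end{proof}

\subsubsection{Jumps and their expansion}

Let $T$ be a stochastic matrix on $\Omega$, and let $U\subseteq\Omega$ be such that $Q=T[U,U]$ is a chain. Call a nonnegative matrix $A$ supported on $U\times U$ \emph{admissible} if
\[
T'=T+A(T-I)
\]
is nonnegative. Equivalently, $Q+A(Q-I)\ge0$. Write $a_v$ for row $v$ of $A$, and put $f_v=T(v,\cdot)+a_vT$. Then $T'(v,\cdot)=f_v-a_v$.

Define the \emph{backward chain} $B$, on the pairs $(v,y)$ with $f_v(y)>0$, by
\[
B\bigl((v,y),(v,x)\bigr)=\frac{a_v(x)T(x,y)}{f_v(y)} .
\]
All other entries are zero. Its walk dies at $(v,y)$ with probability $T(v,y)/f_v(y)$.

\begin{lemma}\label{lem:jump}
Let $A$ be admissible, with at most $\beta\ge1$ nonzeros in each column.
\begin{enumerate}
\item[(a)] For each $v$, there is a randomized stopping rule for the $T$-walk from $v$ whose endpoint has law $T'(v,\cdot)$. It takes at least one step, and all interior states of its path lie in $U$.
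\item[(b)] Given that the endpoint is $w$, the interior states in reverse order are distributed as the states visited by the $B$-walk after its start at $(v,w)$.
\item[(c)] $B$ is a chain with $\tr G_B=O(\beta(\nnz T+\tr G_Q))$. Both $\nnz T'$ and $\nnz B$ are $O(\beta\nnz T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $v$ and drop the subscripts. Let $\gamma(y)=a(y)/f(y)\in[0,1]$, with $\gamma(y)=0$ if $a(y)=0$, and let $\Gamma=\diag(\gamma)$. The rule takes one step. After that, on each arrival at a state $y$, it continues with probability $\gamma(y)$.

The nonzero rows of $\Gamma T$ lie in $U$, so its spectral radius is at most that of $Q$. The expected arrival counts thus form the unique solution of $z=T(v,\cdot)+z\Gamma T$. The vector $f$ solves this equation. Hence the rule stops at $w$ with probability $f(w)(1-\gamma(w))=T'(v,w)$, which proves (a).

Given the endpoint $x_{r+1}=w$, the interior $x_1,\dots,x_r$ has probability
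\[
\frac{T(v,x_1)\prod_{j=1}^r\gamma(x_j)T(x_j,x_{j+1})}{f(w)}
=\frac{T(v,x_1)}{f(x_1)}\prod_{j=1}^r\frac{a(x_j)T(x_j,x_{j+1})}{f(x_{j+1})}.
\]
This proves (b).

The block of $B$ belonging to $v$ is diagonally similar to a principal submatrix of $(\Gamma T)^\top$. So $B$ is a chain. The diagonal entry of $G_B$ at $(v,y)$ is at most $G_Q(y,y)$ if $a_v(y)>0$, and equals $1$ otherwise. Each row of $T$ contributes to at most $\beta+1$ rows of $T'$ and blocks of $B$. This gives (c).
\end{proof}

\subsubsection{Reducing the trace}

The next lemma is the core of the algorithm.

\begin{lemma}\label{lem:shortcut}
Let $Q$ be a tame chain on $N$ states. With $\tO(\nnz Q+\tr G_Q)$ work and polylogarithmic depth, whp we can compute a nonnegative matrix $A$ with $O(\ell^4)$ nonzeros per column such that $Q'=Q+A(Q-I)$ is a chain with $\tr G_{Q'}=O(N\ell^3)$.
\end{lemma}

Let $v_1,\dots,v_N$ be a uniformly random order, and put $R_k=\{v_1,\dots,v_k\}$ and $\theta=1/\ell^2$. Let $h_k(x)$ be the probability that the $Q$-walk from $x$ hits $R_k$ and first does so at $v_k$. Hitting times include time zero. Equivalently, $h_k(x)$ is the probability that $v_k$ is a record.

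Run Lemma~\ref{lem:stitch}(b) independently $\Theta(\ell^3)$ times with this order. Define the \emph{region} $C_k$ as the set of states $x$ such that $v_k$ is a record of one of the sample walks from $x$. Then $v_k\in C_k$ and $C_k\cap R_{k-1}=\emptyset$. Whp, every state belongs to $O(\ell^4)$ regions, and
\begin{equation}\label{eq:theta}
h_k(x)\le\theta\qquad\text{for all $k$ and all }x\notin C_k .
\end{equation}
Indeed, a pair with $h_k(x)>\theta$ is missed with probability at most $(1-\theta)^{\Theta(\ell^3)}$.

For the analysis, we use the exact sample walks from the coupling and add to $C_k$ any state that violates~\eqref{eq:theta}. Whp this changes nothing. Let $\mathcal F_k$ be generated by the sample walks and $v_1,\dots,v_k$. The region $C_k$ is determined by $\mathcal F_k$. Given $\mathcal F_{k-1}$, the state $v_k$ is uniform outside $R_{k-1}$.

Define the \emph{ideal jump chain} $Q^\circ$ by letting $Q^\circ(v_k,w)$ be the probability that the $Q$-walk from $v_k$ first leaves $C_k$ at $w$. Put $\rho_k=\sum_wQ^\circ(v_k,w)h_k(w)$, so that $\rho_k\le\theta$. Starting from the row vector $\nu_0=0$, define
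\[
b_k=1+\nu_{k-1}h_k,\qquad c_k=\frac{b_k}{1-\rho_k},\qquad \nu_k=\nu_{k-1}+c_kQ^\circ(v_k,\cdot).
\]
These quantities are determined by $\mathcal F_k$.

\begin{claim}\label{clm:trace}
$\tr G_{Q^\circ}\le\sum_kc_k$.
\end{claim}

\begin{proof}
Let $G_i$ be the Green's function of $Q^\circ$ killed on $R_{i-1}$, extended by zeros. Splitting at the first visit to $v_i$ gives $G_i(x,x)-G_{i+1}(x,x)\le G_i(v_i,x)$. Summing over $i$,
\[
G_{Q^\circ}(x,x)\le c(x):=\sum_iG_i(v_i,x).
\]
Here $c(x)$ is the expected total number of visits to $x$ by $N$ walks of $Q^\circ$, the $i$th of which starts at $v_i$ and is killed on $R_{i-1}$.

A jump from a state outside $R_k$ skips no state of $R_k$. Hence $h_k(w)$ is also the probability that the $Q^\circ$-walk from $w$ first meets $R_k$ at $v_k$. Every visit to $v_k$, except the start of walk $k$, has a most recent earlier visit to $R_k$. Classifying visits by that earlier state gives
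\[
c(v_k)=1+\sum_{i\le k}c(v_i)\sum_wQ^\circ(v_i,w)h_k(w).
\]
By induction on $k$, we get $c(v_k)=c_k$.
\end{proof}

\begin{claim}\label{clm:potential}
With probability at least $3/4$, we have $\sum_kc_k=O(N\ell^3)$.
\end{claim}

\begin{proof}
Let $X_k$ be the number of distinct states that a $Q$-walk visits before it hits $R_k$ or dies. Put $\kappa_k(x)=\E_xX_k$. We track the potential $\Phi_k=\nu_k\kappa_k$.

\step{A good event.} Let $K_k=\min\{N,\lceil CN\ell/k\rceil\}$ for a large constant $C$. Let $\mathcal E_k$ be the event that $\Pr_x[X_{k-1}>K_k]\le\theta/N$ for all $x$. This event is determined by $R_{k-1}$. A fixed set of $K_k$ states avoids $R_{k-1}$ with probability at most $(1-K_k/N)^{k-1}$. By averaging, all the events $\mathcal E_k$ hold whp.

On $\mathcal E_k$ we have $\kappa_{k-1}\le2K_k$. Using~\eqref{eq:theta} and $X_k\le X_{k-1}$, we also have
\begin{equation}\label{eq:return}
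\E_w\bigl[X_k\,;\ \text{the walk first meets $R_k$ at $v_k$}\bigr]\le2\theta K_k
\qquad(w\notin C_k).
\end{equation}

\step{The potential added by $v_k$.} Run the $Q$-walk from $v_k$ until it hits $R_{k-1}$ or dies. Let $\sigma_k$ be the expected number of distinct states that it visits after its last visit to $v_k$, excluding a final state in $R_{k-1}$. On $\mathcal E_k$, we have $\sigma_k\le2K_k$.

Split this walk into attempts. An attempt starts at $v_k$, runs until it leaves $C_k$, and then continues until it hits $R_k$. Death ends it at any point. A new attempt begins if $R_k$ is hit at $v_k$. The expected number of attempts is $1/(1-\rho_k)\le2$.

For each attempt, count the distinct states outside $R_k$ from the moment it leaves $C_k$. The expected total count is $Q^\circ(v_k,\cdot)\kappa_k/(1-\rho_k)$. By~\eqref{eq:return}, the attempts that return contribute at most $4\theta K_k$. The one attempt that does not return contributes at most $\sigma_k$. Therefore, on $\mathcal E_k$,
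\begin{equation}\label{eq:phi}
\Phi_k\le\nu_{k-1}\kappa_k+b_k(\sigma_k+4\theta K_k)
\le\nu_{k-1}(\kappa_k+\sigma_kh_k)+2K_k+4\theta K_kb_k .
\end{equation}

\step{Averaging over $v_k$.} Let $r_k=N-k+1$. We claim that, for every $x$,
\begin{equation}\label{eq:avg}
\E[h_k(x)\mid\mathcal F_{k-1}]=\frac{\kappa_{k-1}(x)}{r_k},
\qquad
\E[\kappa_k(x)+\sigma_kh_k(x)\mid\mathcal F_{k-1}]\le\kappa_{k-1}(x).
\end{equation}
Fix a walk from $x$, cut off just before it hits $R_{k-1}$, and suppose that it has $p$ distinct states. It contains $v_k$ with probability $p/r_k$. This gives the first identity.

Define the walk's score as follows. If it does not contain $v_k$, the score is $p$. Otherwise, the score is the number of distinct states before the first visit to $v_k$, plus the number after the last visit to $v_k$. By the strong Markov property, the expected score over the walk is $\kappa_k(x)+\sigma_kh_k(x)$.

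Given that $v_k$ is on the fixed walk, it is uniform among the $p$ states. Each of the two counts is then uniform on $\{0,\dots,p-1\}$, as one sees by ranking the states by first visit or by last visit. Their sum has mean $p-1$. So the average score over $v_k$ is at most $p$, which proves~\eqref{eq:avg}.

\step{Summation.} By~\eqref{eq:phi} and~\eqref{eq:avg}, on $\mathcal E_k$,
\[
\E[\Phi_k\mid\mathcal F_{k-1}]\le\Bigl(1+\frac{4\theta K_k}{r_k}\Bigr)\Phi_{k-1}+6K_k,
\qquad
\E[c_k\mid\mathcal F_{k-1}]\le2+\frac{2\Phi_{k-1}}{r_k}.
\]
We have $\sum_kK_k=O(N\ell^2)$, and
\[
\sum_k\frac{K_k}{r_k}=O(\ell)\sum_k\frac{N}{k(N-k+1)}=O(\ell^2)=O(1/\theta).
\]
Let $I_k$ be the indicator of $\mathcal E_1\cap\dots\cap\mathcal E_k$, which is determined by $\mathcal F_{k-1}$. The first recurrence gives $\E[I_k\Phi_k]=O(N\ell^2)$ for all $k$. The second then gives $\E[I_N\sum_kc_k]=O(N\ell^3)$. Since $I_N=1$ whp, Markov's inequality proves the claim.
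\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shortcut}]
It remains to replace the ideal jumps by computable ones. Let $\tau\le H^{O(1)}$ bound $\|G_Q\|_\infty$, and put $\eta=1/(6N^2\tau^3)$.

For a state $v$ with region $C$, write $Q_C=Q[C,C]$ and $z=Q[v,C]$. The row vector $a_v^\circ=z(I-Q_C)^{-1}$ counts the expected visits at positive times before the walk leaves $C$. Extending it by zeros, we have $Q^\circ(v,\cdot)=Q(v,\cdot)+a_v^\circ(Q-I)$.

Use Lemma~\ref{lem:solve}(a) to find $\tilde a$ with
\[
\|\tilde a(I-Q_C)-(z-2\eta\one^\top)\|_\infty\le\eta ,
\]
and let $a_v$ be the positive part of $\tilde a$. All regions are handled by one block-diagonal system with $O(\ell^4\nnz Q)$ nonzeros.

Since $\tilde a\le z+\tilde aQ_C$, we also have $a_v\le z+a_vQ_C$. Hence the matrix $A$ with rows $a_v$ satisfies $Q'\ge0$. Its columns have $O(\ell^4)$ nonzeros.

Add an absorbing state to $Q$ and apply Lemma~\ref{lem:jump}(a). It shows that every step of $Q'$ represents at least one step of $Q$. The same is true of $Q^\circ$. So both are chains, and their Green's functions have $\infty$-norm at most $\tau$.

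Moreover, $\|a_v-a_v^\circ\|_1\le3\eta N\tau$, so $\|Q'-Q^\circ\|_\infty\le6\eta N\tau$. The identity $G_{Q'}-G_{Q^\circ}=G_{Q'}(Q'-Q^\circ)G_{Q^\circ}$ shows that the two traces differ by at most $1$.

By Claims~\ref{clm:trace} and~\ref{clm:potential}, a trial achieves $\tr G_{Q'}=O(N\ell^3)$ with probability at least $1/2$. Run $O(\ell)$ independent trials, estimate their traces by Lemma~\ref{lem:solve}(b), and keep the one with the smallest estimate.
\end{proof}

\subsubsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda=L^{1/D}$. Give each step of the walk an independent \emph{mark} in $\{0,\dots,D\}$, with $\Pr[\text{mark}\ge i]=\Lambda^{-i}$. If $V$ is the state space of $P$, the marked walk has state space $\Omega=V\times\{0,\dots,D\}$ and transition matrix
\[
T_0\bigl((x,i),(y,j)\bigr)=P(x,y)\Pr[\text{mark}=j].
\]
Let $U_i$ be the set of states with mark less than $i$, and let $Z_i=\Omega\setminus U_i$.

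A \emph{block} from a vertex $x$ is the $T_0$-walk from $(x,0)$ up to its first visit to $Z_D$. Its length is geometric with mean $L$ and is independent of the underlying vertex walk. In particular, it has at least $L$ steps with probability at least $1/e$.

It therefore suffices to generate $q$ independent blocks from given vertices. We repeat this $O(\ell)$ times, continuing from the previous final vertices, and keep the first $L$ steps of each concatenation.

\step{Building the chains.} For $i=1,\dots,D$, define $Q_i=T_{i-1}[U_i,U_i]$. If $i<D$, apply Lemma~\ref{lem:shortcut} to $Q_i$, obtaining $A_i$, and set
\[
T_i=T_{i-1}+A_i(T_{i-1}-I).
\]
By Lemma~\ref{lem:jump}(a) and induction, a $T_i$-walk is a subsequence of a $T_0$-walk, and it includes all visits of that walk to $Z_i$.

We claim that
\begin{equation}\label{eq:reset}
\tr G_{Q_i}=O(\Lambda|\Omega|\ell^3)\qquad(1\le i\le D),
\end{equation}
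with a constant independent of $i$. Let $Q_i'=T_i[U_i,U_i]$. Lemma~\ref{lem:shortcut} gives $\tr G_{Q_i'}=O(|\Omega|\ell^3)$. For $i=0$ this matrix is empty.

Consider a $T_i$-walk killed on $Z_{i+1}$. Each of its arrivals in $Z_i$ lies in $Z_{i+1}$ with conditional probability $1/\Lambda$. These arrivals thus cut the walk into $\Lambda$ stretches in expectation. Given its past, each stretch makes at most $G_{Q_i'}(x,x)$ expected visits to a state $x\in U_i$. It makes at most one visit to a state in $U_{i+1}\setminus U_i$. Hence
\[
\tr G_{Q_{i+1}}\le\Lambda\bigl(\tr G_{Q_i'}+|\Omega|\bigr).
\]
This proves~\eqref{eq:reset} and shows that each $Q_i$ is tame.

By Lemma~\ref{lem:jump}(c), $\nnz T_i\le m(D+1)^2\cdot O(\ell^4)^i$. All the chains are therefore built with $\tO(m\ell^{O(D)}+\Lambda n)$ work.

\step{Sampling and expanding.} Apply Lemma~\ref{lem:stitch}(a) to $Q_D$ from the $q$ starting states. Replace each death by a transition of $T_{D-1}$ conditioned on entering $Z_D$. This produces $q$ independent $T_{D-1}$-walks stopped at $Z_D$. Their expected total length is at most $qL$.

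For $i=D-1,\dots,1$, expand every step $v\to w$ of the current $T_i$-walks. To do so, run independent walks from the states $(v,w)$ in the backward chain of $(T_{i-1},A_i)$, all in one call to Lemma~\ref{lem:stitch}(a). By Lemma~\ref{lem:jump}(a,b) and the strong Markov property, the results are independent $T_{i-1}$-walks. The inserted states lie in $U_i$, so the walks still end at their first visit to $Z_D$. After the last expansion we have the required blocks.

By Lemma~\ref{lem:jump}(c) and~\eqref{eq:reset}, each backward chain has size and trace $\tO(m\ell^{O(D)}+\Lambda n)$. It remains to bound the parameter $\mu$ in each call.

Let $X$ be the total length of the $q$ blocks, and let $\mathcal W$ denote the current walks. Then $\mu\le\E[X\mid\mathcal W]$. A geometric variable with mean $L$ has moment generating function at most $2$ at $1/(2L)$. By Jensen's inequality,
\[
\E\exp\bigl(\E[X\mid\mathcal W]/(2L)\bigr)\le\E\exp\bigl(X/(2L)\bigr)\le2^q .
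\]
So $\mu=O(L(q+\ell))$ whp.

There are polylogarithmically many calls in all, each of polylogarithmic depth, and their total work is as claimed. We abort if the resource bounds are exceeded. A union bound over the failures of the couplings gives total variation distance at most $1/H\le p_f$.
\end{proof}

\section{Estimating Random-Walk Probabilities}\label{sec:prob}

As in~\cite{BJTWY25}, an estimate $\hat p$ of a probability $p$ is \emph{correct} if $|\hat p-p|<\eps\max\{p,\delta\}$. The single-pair, single-source, and single-target problems ask for an entry, a row, and a column of $\pi$, respectively. The single-node problem asks for $\frac1n\sum_s\pi(s,t)$, with $\delta=\alpha/n$.

\subsection{Known upper bounds}

Power iteration needs $\tO(1/\alpha)$ consecutive matrix--vector products. Directed Laplacian solvers reduce the sequential time to $\tO(m)$~\cite{CKP16,CKP17,CKK18,PS22}. We give a parallel solver within their framework.

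\subsection{Our upper bounds}

\begin{theorem}\label{thm:ppr}
Let $H\ge m/(\alpha\eps\delta p_f)$. Each of the four PPR problems can be solved with $\tO(m)$ work and polylogarithmic depth. With probability at least $1-p_f$, all the estimates are correct.
\end{theorem}

\begin{proof}
The chain $Q=(1-\alpha)P$ has $\|G_Q\|_\infty=1/\alpha$ and $\pi=\alpha G_Q$. By Lemma~\ref{lem:solve}(a), we can compute any row or column of $\pi$ with additive error less than $\eps\delta$.
\end{proof}

\begin{theorem}\label{thm:lstep}
Let $H\ge mL/(\eps\delta p_f)$. Correct estimates of $P^L(s,t)$ for all $t$ can be computed, with probability at least $1-p_f$, in polylogarithmic depth and with
\[
\tO\bigl(m\,2^{O(\sqrt{\log L\log\ell})}+L/(\eps^2\delta)\bigr)
\]
work.
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:main} to generate $\Theta(\ell/(\eps^2\delta))$ walks from $s$, and return the empirical distribution of their endpoints. The Chernoff bound gives correctness.
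\end{proof}

The rest of this section proves Lemma~\ref{lem:solve}. It uses nothing from Section~\ref{sec:walks}.

\subsubsection{Sparsification}

Given two nonnegative vectors with the same sum, we can find a nonnegative matrix with these row and column sums whose number of nonzeros is at most their total dimension. Lay out both vectors along one interval and intersect the two partitions. We call this matrix a \emph{patch}. It is computed by prefix sums and sorting.

The following is a parallel version of the singular-value sparsification of~\cite{APP23}. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:sparsify}
Let $B$ be a nonnegative $a\times b$ matrix with total weight $H^{O(1)}$. Let $\xi\ge\ell^{-O(1)}$ and $\eta\ge H^{-O(1)}$. With $\tO(\nnz B)$ work and polylogarithmic depth, whp we can compute a nonnegative $\tilde B$ with $\tO(a+b)$ nonzeros and the same row and column sums as $B$, such that for all $x,y'\in\mathbb R^a$ and $x',y\in\mathbb R^b$,
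\[
|x^\top(\tilde B-B)y|\le\xi\Bigl(\sum_{u,v}B(u,v)(x_u-x'_v)^2\Bigr)^{1/2}\Bigl(\sum_{u,v}B(u,v)(y'_u-y_v)^2\Bigr)^{1/2}+\eta\|x\|_\infty\|y\|_\infty .
\]
\end{lemma}

\subsubsection{Row- and column-dominant systems}

\begin{lemma}\label{lem:rcdd}
Let $S$ have nonpositive off-diagonal entries and diagonal entries at most $H^{O(1)}$. Suppose that all its row and column sums are at least $\lambda\ge H^{-O(1)}$. For any constant $c$, whp we can compute $S^{-1}b$ with entrywise error at most $H^{-c}\|b\|_\infty$, using $\tO(\nnz S)$ work and polylogarithmic depth.
\end{lemma}

\begin{proof}
Add a ground vertex $g$. Define edge weights $W(u,v)=-S(u,v)$ for $u\ne v$. Let $W(u,g)$ and $W(g,u)$ be the row sum and column sum of $S$ at $u$. This graph is Eulerian, meaning that in-weight equals out-weight at every vertex. The matrix $S$ is its Laplacian with $g$ deleted.

All test vectors below vanish at $g$. For such vectors,
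\begin{equation}\label{eq:energy}
x^\top Sx=\|x\|_W^2:=\tfrac12\sum_{u,v}W(u,v)(x_u-x_v)^2\ge\lambda\|x\|_2^2 .
\end{equation}
We construct Eulerian graphs on vertex sets $V_j\cup\{g\}$, where $V_0\supseteq V_1\supseteq\dots\supseteq V_k=\emptyset$ and $k=O(\ell)$. Their grounded Laplacians are $S_0=S,S_1,\dots$, and we write $\|x\|_j^2=x^\top S_jx$.

Let $\Sc_j$ be the Schur complement of $S_j$ onto $V_{j+1}$. For $\zeta=c_0/\ell^2$, with $c_0$ a small constant, we will ensure that $E_{j+1}=S_{j+1}-\Sc_j$ satisfies
\begin{equation}\label{eq:level}
|x^\top E_{j+1}y|\le\zeta\|x\|_{j+1}\|y\|_{j+1}.
\end{equation}

\step{Choosing the eliminated set.} At level $0$, take $F=\emptyset$, so that this level only sparsifies. At each later level the graph will have $\tO(|V_j|)$ edges. Delete its self-loops, which does not change $S_j$.

At least half the vertices of $V_j$ have polylogarithmically many out-neighbors. Sample each of these with probability $1/4$. Retain a sampled vertex if at most half its out-weight goes to sampled vertices. The expected number retained is at least $|V_j|/16$. So, among $O(\ell)$ trials, whp one retains at least $|V_j|/32$ vertices. Let $F$ consist of $\lceil|V_j|/32\rceil$ of them, and set $V_{j+1}=V_j\setminus F$.

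\step{Approximating the Schur complement.} Let $W$ be the current graph, and put $C=V_{j+1}\cup\{g\}$. Let $\Pi$ be the transition matrix that follows $W$ from $F$ and stays fixed on $C$. Let $\Pi^\infty$ be its matrix of absorption probabilities in $C$.

Put $B_0=W[C,\cdot]$, and let $B_{t+1}$ be the sparsification of $B_t\Pi$ given by Lemma~\ref{lem:sparsify}. Each product has nearly linear size because the rows of $\Pi$ are sparse. For the analysis, define $W_t=B_t\Pi^\infty$.

The graph $W_0$ is Eulerian with the same degrees on $C$ as $W$, and its grounded Laplacian is $\Sc_j$. Every $W_t$ has the same row and column sums as $W_0$.

Apply the inequality of Lemma~\ref{lem:sparsify} with left test vector $x$, right test vector $\Pi^\infty y$, and auxiliary vectors $x'=\Pi^\infty x$ and $y'=y$. By Jensen's inequality,
\[
\sum_{u,w}(B_t\Pi)(u,w)\bigl(x_u-(\Pi^\infty x)_w\bigr)^2\le\sum_{u,v}W_t(u,v)(x_u-x_v)^2=2\|x\|_{W_t}^2,
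\]
and the same holds for $y$. Consequently,
\begin{equation}\label{eq:inner}
|x^\top(W_{t+1}-W_t)y|\le2\xi\|x\|_{W_t}\|y\|_{W_t}+\eta\|x\|_\infty\|y\|_\infty .
\end{equation}

The total weight of the $F$-columns of $B_t$ at least halves in each step. After $t=O(\ell)$ steps it is at most $\eta/2$. Replace the contribution of these columns to $W_t$ by a patch. Its row sums are those of $B_t[\cdot,F]$. Its column sums are the degrees minus the column sums of $B_t[\cdot,C]$. The additional error is at most $\eta\|x\|_\infty\|y\|_\infty$. This defines the next graph, which is Eulerian and has $\tO(|V_j|)$ edges.

Choose $\xi$ to be a sufficiently small constant times $\zeta/\ell$, and put $\eta=\xi\lambda/4$. As long as the energy is at least $\lambda\|x\|_2^2/4$, each step changes it by a factor $1\pm3\xi$. Exact elimination preserves a lower bound on the energy, by~\eqref{eq:iso} below. There are $O(\ell^2)$ steps overall, so by induction this lower bound persists. Summing~\eqref{eq:inner} within a level proves~\eqref{eq:level}.

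Total edge weight never increases. Thus all the norms $\|\cdot\|_j$ are within a factor $H^{O(1)}$ of the Euclidean norm.

\step{The preconditioner.} At level $j$, split $S_j$ into blocks indexed by $F$ and $K=V_{j+1}$. Let $J_j$ be $S_{FF}^{-1}$ padded with zeros, and put
\[
X_j=\begin{pmatrix}-S_{FF}^{-1}S_{FK}\\ I\end{pmatrix},\qquad
Y_j^\top=\begin{pmatrix}-S_{KF}S_{FF}^{-1}&I\end{pmatrix},\qquad
M_j=J_j+X_jM_{j+1}Y_j^\top ,
\]
with $M_k$ empty. The block inversion formula and downward induction give $M_0=(S+\sum_jE_j)^{-1}$, where each $E_j$ is padded with zeros. Direct multiplication gives
\begin{equation}\label{eq:iso}
\|X_jx\|_j^2=\|Y_jx\|_j^2=x^\top\Sc_jx .
\end{equation}

Write $\|\cdot\|_j^*$ for the dual norm. By~\eqref{eq:level} and~\eqref{eq:iso},
\[
\|X_jx\|_j\le(1+\zeta)\|x\|_{j+1},\qquad \|Y_j^\top b\|_{j+1}^*\le(1+\zeta)\|b\|_j^* .
\]
Also, $z=J_jb$ satisfies $\|z\|_j^2=z^\top b$, so $\|J_jb\|_j\le\|b\|_j^*$. Unrolling the recursion gives $\|M_jb\|_j\le O(k)\|b\|_j^*$.

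If $b$ is supported on $V_j$, then
\[
(M_0b)|_{V_i}=
\begin{cases}
X_i\cdots X_{j-1}M_jb,&i\le j,\\
M_iY_{i-1}^\top\cdots Y_j^\top b,&i>j.
\end{cases}
\]
In both cases its $\|\cdot\|_i$-norm is $O(k)\|b\|_j^*$. Now $I-M_0S=M_0\sum_jE_j$. In the norm $\max_i\|x|_{V_i}\|_i$, this operator therefore has norm $O(k^2\zeta)\le1/4$.

To apply $S_{FF}^{-1}$, use $O(\ell)$ terms of its Neumann series, which converges because $\|\Pi[F,F]\|_\infty\le1/2$. This perturbs $J_j$, $X_j$, and $Y_j$ by an arbitrarily small inverse polynomial in the norms above. The resulting operator $\tilde M_0$ thus gives contraction at most $1/2$. We finish with $O(\ell)$ iterations of $x\leftarrow x+\tilde M_0(b-Sx)$. Each uses polylogarithmically many sparse matrix--vector products.
\end{proof}

\subsubsection{General chains}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
For $0<\sigma\le1$, let $K_\sigma=(1+\sigma)I-Q$. Its inverse is nonnegative, is entrywise at most $G_Q$, and satisfies $\|\sigma K_\sigma^{-1}\|_\infty\le1$.

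Suppose that $\sigma\ge H^{-O(1)}$, and that we have a vector $p$ with entries at most $H^{O(1)}$ and $p^\top K_\sigma\ge\frac12\one^\top$. Then $p\ge\frac14\one$. The matrix $S=\diag(p)K_\sigma$ has column sums at least $1/2$ and row sums at least $\sigma/4$. Lemma~\ref{lem:rcdd}, applied to $S$ and $S^\top$, lets us apply $K_\sigma^{-1}$ and its transpose to any inverse-polynomial accuracy.

A sufficiently accurate approximation of $\one^\top K_\sigma^{-1}$ serves as $p^\top$. For $\sigma=1$, we obtain it from $K_1^{-1}=\sum_{j\ge0}2^{-j-1}Q^j$. We pass from $\sigma$ to $\sigma/2$ using
\[
K_{\sigma/2}^{-1}=\sum_{j\ge0}(\sigma/2)^jK_\sigma^{-j-1}.
\]
Both series converge geometrically, so $O(\ell)$ terms suffice. Errors do not accumulate across values of $\sigma$, because only the inequality for $p$ is carried forward. After $O(\ell)$ halvings,
\[
\|G_Q-K_\sigma^{-1}\|_\infty\le\sigma\|G_Q\|_\infty^2
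\]
is as small an inverse polynomial as we wish. This proves (a).

For (b), we use a random projection as in~\cite{SS11,CKP16}. Take the final matrix $S$. By~\eqref{eq:energy}, $z^\top Sz=\|Uz\|_2^2$, where $U$ has the row $\sqrt{W(u,v)/2}\,(e_u-e_v)^\top$ for each edge, with $e_g=0$. Substituting $z=S^{-1}e_x$ gives $S^{-1}(x,x)=\|US^{-1}e_x\|_2^2$.

For a vector $\chi$ of independent random signs, compute $y=S^{-\top}U^\top\chi$. Then $\E\,y(x)^2=S^{-1}(x,x)$ and $\E\,y(x)^4\le3S^{-1}(x,x)^2$. A median of means over $O(\ell)$ trials estimates all these diagonal entries within a factor $1\pm\frac14$ whp.

Finally, $K_\sigma^{-1}(x,x)=p(x)S^{-1}(x,x)$. The additive errors are negligible because $G_Q(x,x)\ge1$. Doubling the estimates gives the numbers $d(x)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:sparsify}}\label{app}

We follow the sample-and-patch method of~\cite{CKP17}. We use the parallel expander decomposition of~\cite{CMPS25}, which states the following. Given an unweighted undirected graph with $M$ edges and a parameter $\phi$, a randomized algorithm partitions the vertices so that every induced part has conductance at least $\phi$ and only $\tO(\phi M)$ edges cross between parts. It takes $\tO(M/\phi^2)$ work and $\tO(1/\phi^4)$ depth.

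We take $\phi=\ell^{-O(1)}$ small enough that at most half the edges cross. We need only the spectral gap $\Omega(\phi^2)$ given by Cheeger's inequality. Such a gap can be tested by power iteration, so repetition makes the failure probability $H^{-c}$ even on small graphs.

\step{Decomposition.} Replace all entries of $B$ smaller than $\eta/(2\nnz B)$ by a single patch with the same row and column sums. This contributes error at most $\eta\|x\|_\infty\|y\|_\infty$.

Divide the other entries into $O(\ell)$ classes, within which weights differ by at most a factor of two. View each class as an undirected bipartite graph on the rows and columns. Decompose it, remove the edges inside the parts, and repeat on the crossing edges. This writes the remaining matrix as a sum of pieces, each with weighted spectral gap $\Omega(\phi^2)$. Every row and column occurs in $O(\ell^2)$ pieces.

\step{One piece.} Let $B_0$ be a piece. Let $d_u$ and $d_v$ be its row and column sums, and let $D_1$ and $D_2$ be the corresponding diagonal matrices. For a parameter $\kappa$, keep each entry independently with probability
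\[
p_{uv}=\min\{1,\ \kappa B_0(u,v)(1/d_u+1/d_v)\},
\]
and divide it by $p_{uv}$ if it is kept. Call the result $\hat B$. Whp, its number of entries is $O(\kappa+\ell)$ times the number of vertices in the piece.

The matrix $D_1^{-1/2}(\hat B-B_0)D_2^{-1/2}$ is a sum of independent centered matrices of norm at most $1/\kappa$. Both variance matrices are diagonal, and their entries are at most $1/\kappa$. For example, at row $u$,
\[
\sum_{v:\,p_{uv}<1}\frac{B_0(u,v)^2}{p_{uv}d_ud_v}\le\sum_v\frac{B_0(u,v)}{\kappa d_u}=\frac1\kappa .
\]
For $\kappa\ge\ell$, the matrix Bernstein inequality~\cite{Tro12} bounds the norm of this sum by $\psi=O(\sqrt{\ell/\kappa})$ whp. By the scalar Bernstein inequality, all row and column sums of $\hat B$ are within a factor $1\pm\psi$ of those of $B_0$.

Divide $\hat B$ by $1+\psi$, and add a patch that restores the row and column sums exactly. Call the result $\tilde B_0$. The row and column sums of the patch are at most $2\psi$ times the original ones. By Cauchy--Schwarz, its normalized norm is at most $2\psi$. Hence
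\[
\|D_1^{-1/2}(\tilde B_0-B_0)D_2^{-1/2}\|_2=O(\psi).
\]

The difference $\tilde B_0-B_0$ has zero row and column sums, so we may shift $x$ and $y$ by constants. The spectral gap, applied to the function $(x,x')$ on the bipartite graph, gives
\[
\min_t\sum_ud_u(x_u-t)^2\le O(\phi^{-2})\sum_{u,v}B_0(u,v)(x_u-x'_v)^2 .
\]
The analogous bound holds for $(y',y)$. Taking $\kappa=\Theta(\ell/(\xi^2\phi^4))$ therefore proves the required inequality for this piece, without the additive term.

\step{Summation.} Add the sparsified pieces. Cauchy--Schwarz over the pieces gives the inequality for $B$. The total number of nonzeros is $\tO(a+b)$, and every operation above takes nearly linear work and polylogarithmic depth. \qed

\end{document}
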